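\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newcommand{\e}{\varepsilon}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ab}{\mathbf{a}}
\newcommand{\fb}{\mathbf{f}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Am}{\mathsf{A}}
\newcommand{\He}{\mathsf{H}}
\newcommand{\Qf}{\mathsf{Q}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
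\newtheorem{theorem}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title[$L^p$-Norm Bounds via Amplification and Incidence Geometry]{$L^p$-Norm Bounds for Automorphic Forms via Amplification and Incidence Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an $L^2$-normalised Hecke--Maa\ss{} cusp form $g$ of Laplacian eigenvalue $\lambda_g$ on the modular surface satisfies $\|g\|_p \ll_\e \lambda_g^\e$ for every $p \leq 14/3$. This is the bound conjectured by Iwaniec and Sarnak, which Ki proved for $p \leq 4$. On compact sets, we also bound the $L^6$-norm by $\lambda_g^{1/24+\e}$, which halves Sogge's exponent. Both results are unconditional, and both hold on compact arithmetic surfaces arising from quaternion algebras.

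We expand $g$ in wave packets along geodesics. By amplification and the separation of rational points on $\SL_2$, the packets that crowd through a common point carry little mass. The remaining packets are treated by the two-ends Furstenberg inequality of Wang and Wu together with a square function inequality in $L^{14/3}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{\texorpdfstring{$L^p$}{Lp}-Norm Bounds Beyond the Fourth Moment}

The growth of the $L^p$-norms of a Laplacian eigenfunction with its eigenvalue measures how strongly the eigenfunction can concentrate. On a compact part of a hyperbolic surface, essentially no growth is expected for any $p$. We confirm this for arithmetic eigenfunctions in a range of $p$ that extends well past the fourth moment.

Take first $\Gamma = \SL_2(\Z)$, and let $g$ be a Hecke--Maa\ss{} cusp form on $\Gamma \backslash \Hb$ with $\|g\|_2 = 1$ and Laplacian eigenvalue $\lambda_g = \frac14 + t_g^2$. Humphries and Khan \cite[Theorem 1.1]{HK22} proved that $\|g\|_4 \ll_\e \lambda_g^{3/304+\e}$, and Ki \cite{Ki23} improved this to $\|g\|_4 \ll_\e \lambda_g^\e$. Our main theorem replaces $4$ by $14/3$.

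\begin{theorem}
\label{thm:main}
With $g$ as above, we have that
\[\|g\|_{\frac{14}{3}} \ll_\e \lambda_g^\e.\]
\end{theorem}

The same argument controls the sixth moment.

\begin{theorem}
\label{thm:L6}
For every compact $\mathcal{K} \subseteq \Gamma \backslash \Hb$, we have that $\|g|_{\mathcal{K}}\|_6 \ll_{\mathcal{K},\e} \lambda_g^{1/24+\e}$.
\end{theorem}

Elliptic estimates on discs of radius $\lambda_g^{-1/2}$ bound the sup-norm of $g$ on $\mathcal{K}$ by $O(\lambda_g^{1/p})$ times its $L^p$-norm on a neighbourhood of $\mathcal{K}$. Theorem \ref{thm:L6} therefore contains the sup-norm exponent $5/24$ of Iwaniec and Sarnak \cite{IS95} on compact sets, and H\"{o}lder's inequality fills in the other values of $p$.

\begin{corollary}
\label{cor:Lp}
For $\mathcal{K}$ compact and $p \in [2,\infty]$, we have that $\|g|_{\mathcal{K}}\|_p \ll_{\mathcal{K},\e} \lambda_g^{\sigma(p)+\e}$, where
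\[\sigma(p) = \begin{dcases*}
0 & for $2 \leq p \leq \frac{14}{3}$, \\
\frac{3}{16} - \frac{7}{8p} & for $\frac{14}{3} \leq p \leq 6$, \\
\frac{5}{24} - \frac{1}{p} & for $6 \leq p \leq \infty$.
\end{dcases*}\]
\end{corollary}

On the whole modular surface, Theorem \ref{thm:main} and \cite{IS95} give the exponent $\frac{5}{24} - \frac{35}{36p}$ for $p \geq 14/3$. We use the Fourier expansion of $g$ only to control the cusp, so the method applies to other arithmetic surfaces.

\begin{theorem}
\label{thm:general}
Fix a squarefree integer $q$. Theorems \ref{thm:main} and \ref{thm:L6} and Corollary \ref{cor:Lp} hold for $L^2$-normalised Hecke--Maa\ss{} newforms when $\Gamma = \Gamma_0(q)$. They also hold when $\Gamma = \Gamma^D$ is the norm one group of a maximal order in the indefinite quaternion division algebra $D$ over $\Q$ of discriminant $q$.
\end{theorem}

All of these surfaces are treated simultaneously below.

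\subsection{Related Results}

\subsubsection{The Iwaniec--Sarnak Conjecture}

On any compact surface, Sogge \cite{Sog88} obtained the exponents $1/16$, $1/14$, and $1/12$ of $\lambda_g$ for $p = 4$, $14/3$, and $6$. For the surfaces considered here, much more is expected.

\begin{conjecture}[Iwaniec--Sarnak; see {\cite[Conjecture 4]{Sar03}}]
\label{conj:IS}
The bound $\|g|_{\mathcal{K}}\|_p \ll_{\mathcal{K},\e} \lambda_g^\e$ holds for every compact $\mathcal{K}$ and every $p \in [2,\infty]$.
\end{conjecture}

Our results settle this for $p \leq 14/3$. We do not reach the full conjecture, nor the value $p = 24/5$ that would match the sup-norm exponent $5/24$; see Section \ref{sect:limits}.

\subsubsection{The Fourth Moment}

The method of \cite{HK22} converts $\|g\|_4^4$ into a moment of $L$-functions and applies spectral reciprocity. It gives the exponent $3/304$ on all of the surfaces in Theorem \ref{thm:general}, and the exponent $0$ under the generalised Lindel\"{o}f hypothesis. Ki's proof instead exploits the oscillation of the Bessel functions in the Fourier expansion. Recently Zhu \cite{Zhu26} has proved that $\|g\|_4^4 \to 3$ on the modular surface with its probability measure. These last two works require a cusp, and all three are specific to $p = 4$.

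\subsubsection{Higher Moments}

Interpolating Ki's bound with \cite{IS95} gives the exponents $5/168$ at $p = 14/3$ and $5/72$ at $p = 6$, in place of our $0$ and $1/24$. On $\Gamma^D \backslash \Hb$, Hou and Huang \cite{HH26} obtained the exponent $5/72$ at $p = 6$ by combining amplification with microlocal Kakeya--Nikodym estimates. Their work is the closest to ours in outline. It builds on the relation between $L^p$-norms and mass in geodesic tubes (see \cite{BS17}) and on Marshall's amplification along geodesics \cite{Mar16}.

\subsection{Method of Proof}

\subsubsection{Reduction to Sums of Wave Packets}

Put $T \coloneqq t_g$, which we assume to be large, and $\delta \coloneqq T^{-1/2}$. Near any point, $g$ splits into boundedly many sums of the form
\[f[\ab] \coloneqq \sum_{\tau \in \T} a_\tau f_\tau\]
on a fixed small square $Q_0$. Here $\T$ is a $\delta$-separated subset of a plane that parametrises geodesics, and the wave packet $f_\tau$ is a bounded function concentrated within distance $\delta$ of the geodesic $\tau$. The family of coefficients $\ab = \ab(x)$ depends on a base point $x \in \SL_2(\R)$, whose height in the cusp is denoted by $\hgt(x) \geq 1$. All of this is defined in Section \ref{sect:prelim}.

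A \emph{subfamily} of $\ab$ is obtained by replacing some coefficients by zero. For a power of two $w \in [\delta,1]$, a \emph{$w$-cell} is a half-open dyadic square $\square$ of side $w$ in the plane of geodesics. We define the \emph{mass} of $\ab$ and the \emph{amplitude} of a $w$-cell by
\[\mm(\ab) \coloneqq \delta \sum_{\tau \in \T} |a_\tau|^2, \qquad A(\square) \coloneqq \Big(\frac{\delta}{w} \sum_{\tau \in \T \cap \square} |a_\tau|^2\Big)^{\frac12}.\]
A \emph{$(w,\theta)$-bush} consists of the $O(\theta/w)$ cells containing the geodesics that pass within about $w$ of a given point, in directions from a given arc of length $\theta$; see Section \ref{sect:packets}. We say that $\ab$ is \emph{$\kappa$-regular} if
\begin{equation}
\label{eqn:regular}
\sum_{\square \in \BB} A(\square) \leq \kappa \Big(\frac{\theta}{w}\Big)^{\frac34}
\end{equation}
for all powers of two $\delta \leq w \leq \theta \leq 1$ and all $(w,\theta)$-bushes $\BB$. Our theorems follow from two propositions. The first is arithmetic and the second is purely analytic.

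\begin{proposition}
\label{prop:arithmetic}
Suppose that $Y \coloneqq \hgt(x) \leq T^2$. Then $\ab(x)$ is a sum of $O(\log T)$ subfamilies, each of which is $\kappa$-regular and of mass $O_\e(T^\e Y^{4/3} \kappa^{-4})$ for some $\kappa \in [Y^{1/3},T]$.
\end{proposition}

\begin{proposition}
\label{prop:analytic}
If $\ab$ is any $\kappa$-regular family with $1 \leq \kappa \leq T$, then
\[\int_{Q_0} |f[\ab]|^{\frac{14}{3}} \ll_\e T^\e \kappa^{\frac83} \mm(\ab) + T^{-1}, \qquad \sup_{Q_0} |f[\ab]| \ll_\e \kappa T^{\frac38+\e}.\]
\end{proposition}

\subsubsection{Amplification}

For Proposition \ref{prop:arithmetic}, we amplify as in \cite{IS95}, but on many bushes at once. As in the entropy bound of Bourgain and Lindenstrauss \cite{BL03}, the Hecke relations are used to spread the mass of a microlocal lift of $g$. The difficult case is that most of the Hecke eigenvalues $\lambda_g(p)$ are small, so that the amplifier must be supported on squares of primes. The Hecke returns are then \emph{rational} points of the norm one group. For a division algebra, such points of denominator at most $N$ are $\gg 1/N$ apart, which is an instance of the simplex lemma for quadrics \cite{KS18}. This bounds the returns between any two bushes. For $\SL_2(\Q)$, the points can cluster on unipotent lines, and these lines require a further count.

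\subsubsection{Incidence Geometry}

For Proposition \ref{prop:analytic}, we follow the strategy of Wang and Wu \cite{WW24} (see also \cite{Wu25}), who combine their two-ends Furstenberg inequality with refined decoupling \cite{GIOW20}. We quote the former. In place of the latter, we prove a square function inequality for hyperbolic wave packets by the high--low method of \cite{GSW19,GMW24}. Condition \eqref{eqn:regular} involves an $\ell^1$-norm so that its consequences survive when packets are discarded and the rest are re-expanded at a smaller scale.

Throughout, $A \lesssim B$ means that $A \ll_\e T^\e B$ for every $\e > 0$, and \emph{negligible} means $O_N(T^{-N})$ for every $N$. Implied constants may depend on $\Gamma$. The letter $C$ denotes large constants, not always the same.

\section{Automorphic Preliminaries}
\label{sect:prelim}

\subsection{Hecke Operators and Mass in the Cusp}

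Let $G \coloneqq \SL_2(\R)$, and write
\[\mathrm{n}(\xi) = \begin{pmatrix} 1 & \xi \\ 0 & 1 \end{pmatrix}, \quad \bar{\mathrm{n}}(\xi) = \begin{pmatrix} 1 & 0 \\ \xi & 1 \end{pmatrix}, \quad \mathrm{a}(y) = \begin{pmatrix} y^{1/2} & 0 \\ 0 & y^{-1/2} \end{pmatrix}, \quad \mathrm{k}(\vartheta) = \begin{pmatrix} \cos\vartheta & -\sin\vartheta \\ \sin\vartheta & \cos\vartheta \end{pmatrix}.\]
We refer to $\Gamma = \Gamma_0(q)$ as the \emph{split case} and to $\Gamma = \Gamma^D$ as the \emph{compact case}. Let $\OO \subset M_2(\R)$ be the corresponding Eichler order or maximal order, and let $\OO(l)$ be its set of elements of determinant $l$. For $(l,q) = 1$, the Hecke operator
\[(\He_l F)(y) \coloneqq l^{-\frac12} \sum_{\gamma \in \Gamma \backslash \OO(l)} F(l^{-\frac12} \gamma y)\]
is self-adjoint on $L^2(\Gamma \backslash G)$.

In the split case, $\hgt(x)$ is the largest of $1$ and the numbers $|v|^{-2}$ with $0 \neq v \in x^{-1}\Z^2$. In the compact case, $\hgt(x) \coloneqq 1$. The set $\{\hgt \geq Y\} \subseteq \Gamma \backslash G$ has volume $O(1/Y)$, and $\hgt(xh) \asymp \hgt(x)$ for bounded $h$. If $Y = \hgt(x)$ is large, then every bounded element of $x^{-1}\Gamma x$ fixes a shortest vector of $x^{-1}\Z^2$ up to sign. Hence
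\begin{equation}
\label{eqn:stabiliser}
\text{these elements lie on two straight lines contained in $G$ and are $\gg 1/Y$ apart.}
\end{equation}
In particular, the map $h \mapsto \Gamma x h$ is at most $O(\hgt(x))$-to-one on bounded sets.

The representation generated by $g$ is isomorphic to $L^2(\R)$ with the action
\[(\varrho(h)u)(\xi) = |c\xi + d|^{-1-2iT} u\Big(\frac{a\xi+b}{c\xi+d}\Big), \qquad h^{-1} = \begin{pmatrix} a & b \\ c & d \end{pmatrix}.\]
Let $u \mapsto \phi_u$ be the equivariant embedding into $L^2(\Gamma \backslash G)$ that takes $u_\circ(\xi) \coloneqq (1+\xi^2)^{-1/2-iT}$ to $g$. Then $\|\phi_u\|_2 \asymp \|u\|_2$, and $\He_p \phi_u = \lambda_g(p) \phi_u$ for primes $p \nmid q$.

We use the Rankin--Selberg bound \cite[Proposition 19.6]{DFI02}: the Hecke eigenvalues of any Maa\ss{} newform $f$ of level dividing $q$ satisfy
\begin{equation}
\label{eqn:RS}
\sum_{m \leq N} |\lambda_f(m)|^2 \ll_\e N^{1+\e} (1+|t_f|)^\e.
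\end{equation}

\begin{lemma}
\label{lem:cusp}
For every smooth vector $u$ and every $Y > 0$, we have that $\int_{\hgt \geq Y} |\phi_u|^2 \lesssim \|u\|_2^2/Y$.
\end{lemma}

\begin{proof}
Only the split case with $Y$ large needs proof. The Atkin--Lehner involutions permute the cusps transitively and preserve $|\phi_u|$, so it suffices to treat the cusp $\infty$. By the uniqueness of Whittaker functionals, the $m$-th Fourier coefficient of $\xi \mapsto \phi_u(\mathrm{n}(\xi)\mathrm{a}(y))$ has modulus $\mathsf{c}(m) y^{1/2} |\widehat{u}(-my)|$, with $\mathsf{c}(m)$ independent of $u$ and $\mathsf{c}(0) = 0$. Taking $u = u_\circ$ shows that $\mathsf{c}(m)^2 \asymp \lambda_g(|m|)^2 / L(1,\operatorname{ad} g)$. We have that $\sum_{|m| \leq N} \mathsf{c}(m)^2 \lesssim N$. For $N \leq T$, this follows from \eqref{eqn:RS} and the bound $1/L(1,\operatorname{ad} g) \lesssim 1$ of \cite{HL94}, while for $N \geq T$ it follows from \cite[Theorem 3.2]{Iwa02}. Therefore
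\[\int_Y^\infty \int_0^1 |\phi_u(\mathrm{n}(\xi)\mathrm{a}(y))|^2 \, \frac{d\xi \, dy}{y^2} \leq \int_{\R} |\widehat{u}(t)|^2 \sum_{|m| \leq |t|/Y} \mathsf{c}(m)^2 \, \frac{dt}{|t|} \lesssim \frac{\|u\|_2^2}{Y}.\]
Now replace $u$ by $\varrho(\mathrm{k}(\vartheta))u$ and integrate over $\vartheta$.
\end{proof}

\begin{lemma}
\label{lem:Ramanujan}
Let $q < P \leq T^2$ and $\Am \coloneqq P^{-1} \sum_{P \leq p \leq 2P} \He_p$, the sum being over primes. Suppose that $F \in C_c^\infty(\Gamma \backslash G)$ and that the Casimir operator increases the norm of $F$ by a factor of at most $T^{O(1)}$. Then $\|\Am F\|_2^2 \lesssim \|F\|_2^2 + P\|F\|_1^2$.
\end{lemma}

\begin{proof}
Decompose $F$ spectrally. The operator $\Am$ acts by $O(P^{1/2})$ on the constants and by $O(1)$ on the Eisenstein and holomorphic spectrum. By \eqref{eqn:RS}, it acts by $O_\e((P(1+|t_f|))^\e)$ on the component of a Maa\ss{} form $f$. The components with $t_f \geq T^C$ contribute $O(\|F\|_2^2)$ by the hypothesis on $F$.
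\end{proof}

\subsection{Wave Packets}
\label{sect:packets}

We identify $\zeta \in \Hb$ with $z = (z_1,z_2) \coloneqq (\Re\zeta,|\zeta|^2)$. In these coordinates geodesics are straight lines and $i$ becomes $(0,1)$. Put
\[\psi(z,\xi) \coloneqq \log|\zeta-\xi|^2 = \log(\xi^2 - 2z_1\xi + z_2), \qquad \psi' \coloneqq \frac{\partial\psi}{\partial\xi}.\]
For $\tau = (\xi_\tau,\omega_\tau) \in \R^2$, let
\[\Delta_\tau(z) \coloneqq \omega_\tau - \psi'(z,\xi_\tau).\]
The zero set of $\Delta_\tau$ lies on a line $\ell_\tau$ through the boundary point $(\xi_\tau,\xi_\tau^2)$. It is the image of the imaginary axis under $\mathrm{n}(\xi_\tau)\bar{\mathrm{n}}(-\omega_\tau/2)$. The \emph{lift} of a square $\square \subset \R^2$ is
\[\widetilde{\square} \coloneqq \{\mathrm{n}(\xi)\bar{\mathrm{n}}(-\omega/2)\mathrm{a}(y) : (\xi,\omega) \in \square, \ 1 \leq y \leq 2\} \subset G.\]
Its Haar measure is proportional to the area of $\square$, and disjoint squares have disjoint lifts.

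Fix a small constant $c_0 > 0$. Let $Q_0$ be the square of side $c_0$ centred at $(0,1)$. Choose a nonnegative $\chi \in C_c^\infty((-c_0,c_0))$ such that $\sum_k \chi(k^{-1}\xi) = 1$ on $\R \cup \{\infty\}$, where $k$ runs over a finite set of rotations. Choose a nonnegative $\varpi \in C_c^\infty((-1,1))$ with $\sum_{m \in \Z} \varpi(\xi-m)^2 = 1$. Define
\[(Eb)(z) \coloneqq \int_{\R} b(\xi) \chi(\xi) e^{-(\frac12+iT)\psi(z,\xi)} \, d\xi.\]

Let $Q \subseteq Q_0$ be a square with centre $z_Q$ and side $c_0\rho$, where $T\rho$ is at least a fixed power of $T$. We write $3Q$ and $Q^\ast \coloneqq 20Q$ for concentric dilates, and put $\alpha_Q \coloneqq (T\rho)^{-1/2}$ and $\delta_Q \coloneqq \rho\alpha_Q$. For $\tau$ with $\xi_\tau \in \alpha_Q\Z$ and $\Delta_\tau(z_Q) \in \delta_Q\Z$, set
\[e_\tau(\xi) \coloneqq \frac{1}{\sqrt{2\pi\alpha_Q}} \varpi\Big(\frac{\xi-\xi_\tau}{\alpha_Q}\Big) e^{iT(\psi(z_Q,\xi) + \Delta_\tau(z_Q)\xi)}, \qquad f_\tau \coloneqq \alpha_Q^{-\frac12} Ee_\tau.\]
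By Fourier series, the $e_\tau$ form a Parseval frame of $L^2(\R)$. Thus $b = \sum \langle b,e_\tau\rangle e_\tau$, $\|b\|_2^2 = \sum |\langle b,e_\tau\rangle|^2$, and $\|\sum c_\tau e_\tau\|_2^2 \leq \sum |c_\tau|^2$.

For $z \in Q^\ast$, the phase in the integral defining $f_\tau$ has derivative $T\Delta_\tau(z)$ at $\xi_\tau$, and its higher derivatives are $O(T\rho) = O(\alpha_Q^{-2})$. Integration by parts gives
\begin{equation}
\label{eqn:decay}
f_\tau(z) \ll_N \Big(1 + \frac{|\Delta_\tau(z)|}{\delta_Q}\Big)^{-N} \quad \text{for $z \in Q^\ast$.}
\end{equation}
Let $\T_Q$ be the set of those indices with $|\xi_\tau| \leq 2c_0$ and $|\Delta_\tau(z_Q)| \leq 5c_0\rho$, and let $\T \coloneqq \T_{Q_0}$. In the relevant ranges $\nabla_z\psi' = (-2,0) + O(c_0)$. The sum of $|f_\tau|$ over the remaining indices is therefore negligible on $Q$. For $\tau \in \T_Q$, the line $\ell_\tau$ is nearly vertical, crosses $Q^\ast$ from top to bottom, and satisfies
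\[\dist(z,\ell_\tau) \leq |\Delta_\tau(z)| \leq 3\dist(z,\ell_\tau) \quad \text{for $z \in Q^\ast$.}\]
Since $\ell_\tau$ meets the boundary parabola transversally, we also have the implication
\begin{equation}
\label{eqn:lines}
\text{$\ell_\tau$ and $\ell_{\tau'}$ stay within $w$ of each other in $Q^\ast$} \quad \Longrightarrow \quad \xi_\tau - \xi_{\tau'} \ll w/\rho.
\end{equation}

Given $z \in Q_0^\ast$ and a nonempty interval $I \subseteq [-2c_0,2c_0]$ of length at most $\theta$, the associated \emph{$(w,\theta)$-bush} is the set of $w$-cells meeting $\{\tau \in \R^2 : \xi_\tau \in I, \ |\Delta_\tau(z)| \leq w\}$. Finally, the family $\ab(x)$ is defined by
\[a_\tau(x) \coloneqq \delta^{\frac12} \phi_{\overline{e_\tau}}(x) \quad \text{for $\tau \in \T$.}\]

\subsection{Majorants for Amplitudes}

The amplitudes of $\ab(x)$ are dominated by a vector-valued Hecke eigenfunction, which plays the role of a microlocal lift of $g$ (cf.\ \cite{NV21}).

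\begin{lemma}
\label{lem:majorant}
For each power of two $w \in [\delta,1]$, there is a function $\fb_w$ from $\Gamma \backslash G$ to a Hilbert space such that $\He_p\fb_w = \lambda_g(p)\fb_w$ for $p \nmid q$, and such that $\Phi_w \coloneqq \|\fb_w\|$ satisfies
\begin{equation}
\label{eqn:Phicusp}
\int_{\hgt(y) \geq Y} \Phi_w(yh)^2 \, dy \lesssim \frac{1}{Y} \quad \text{for all $Y > 0$ and $h \in G$.}
\end{equation}
Moreover, for every $x \in G$, the amplitudes of $\ab(x)$ on $w$-cells satisfy
\begin{equation}
\label{eqn:majorant}
A(\square) \ll w^{\frac12} \Phi_w(xh) \quad \text{for all $h \in \widetilde{\square}$.}
\end{equation}
\end{lemma}

\begin{proof}
For $\tau \in \T$, let $\widetilde{\tau}$ be the lift of the open square of side $\delta$ centred at $\tau$. These sets are disjoint. If $h \in \widetilde{\tau}$, then $h0 = \xi_\tau + O(\delta)$ and $\psi'(hi,h0) = \omega_\tau + O(\delta)$. Since
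\begin{equation}
\label{eqn:Poisson}
(\varrho(h)u_\circ)(\xi) = \Im(hi)^{\frac12+iT} e^{-(\frac12+iT)\psi(hi,\xi)},
\end{equation}
the quotient $U_1 \coloneqq \delta^{1/2}\overline{e_\tau}/\varrho(h)u_\circ$ satisfies $U_1 \ll 1$ and $U_1' \ll 1/\delta$. Also $u_\circ'(\xi) \ll 1/\delta$ for $\xi \ll \delta$. Hence
\[(\varrho(h)^{-1}\overline{e_\tau})(\xi) = \delta^{-\frac12} U_1(h\xi) u_\circ(\xi) = \delta^{-\frac12} U(\xi/\delta),\]
where $U$ is smooth and supported in $[-C,C]$, with $U, U' \ll 1$.

Fix $U_0 \in C_c^\infty((-2C,2C))$ equal to $1$ on $[-C,C]$. Put $u_m(\xi) \coloneqq \delta^{-1/2} U_0(\xi/\delta) e^{\pi i m\xi/(2C\delta)}$ and $\fb \coloneqq ((1+|m|)^{-1}\phi_{u_m})_{m \in \Z}$, which takes values in $\ell^2$ almost everywhere. Expanding $U$ in a Fourier series of period $4C$ and applying the Cauchy--Schwarz inequality, we obtain
\[a_\tau(x) = \delta^{\frac12} \phi_{\varrho(h)^{-1}\overline{e_\tau}}(xh) \ll \delta^{\frac12} \|\fb(xh)\|.\]
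Thus $\delta|a_\tau(x)|^2 \ll \int_{\widetilde{\tau}} \|\fb(xh)\|^2 \, dh$.

Let $B_w \subset G$ consist of the matrices whose entries are at most $C$ and whose off-diagonal entries are at most $Cw$ in modulus. It has measure $O(w^2)$, and $hB_w \supseteq \widetilde{\tau}$ whenever $h \in \widetilde{\square}$ and $\tau \in \T \cap \square$. We let $\fb_w(y) \in L^2(B_w;\ell^2)$ be the function $b \mapsto w^{-1}\fb(yb)$. Then \eqref{eqn:majorant} holds, and \eqref{eqn:Phicusp} is Lemma \ref{lem:cusp} for the vectors $\varrho(hb)u_m$.
\end{proof}

By \eqref{eqn:majorant}, the mass carried by any set $\NN$ of $w$-cells satisfies
\begin{equation}
\label{eqn:masscells}
w \sum_{\square \in \NN} A(\square)^2 \ll \sum_{\square \in \NN} \int_{\widetilde{\square}} \Phi_w(xh)^2 \, dh.
\end{equation}
Together with \eqref{eqn:stabiliser} and \eqref{eqn:Phicusp}, this shows that $\mm(\ab(x)) \lesssim 1$ uniformly in $x$.

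\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:L6}, and \ref{thm:general}}

We assume Propositions \ref{prop:arithmetic} and \ref{prop:analytic} for the moment.

\begin{proof}
Let $B \subset Q_0$ be a hyperbolic disc centred at $i$, and suppose that $Y = \hgt(x) \leq T^2$. We have that $g(xhi) = \phi_{\varrho(h)u_\circ}(x)$. Insert the partition of unity $\sum_k \chi(k^{-1}\xi)$ into \eqref{eqn:Poisson}, and use the expansion
\[\chi e^{-(\frac12+iT)\psi(z,\cdot)} = \sum_\tau (Ee_\tau)(z) \, \overline{e_\tau},\]
which converges in $C_c^\infty(\R)$. Sobolev's inequality gives $\phi_{\overline{e_\tau}}(xk) \ll (T(1+|\omega_\tau|))^{O(1)}$, so by \eqref{eqn:decay} the indices outside $\T$ contribute negligibly. It follows that $|g(xz)| \ll 1 + \sum_k |f[\ab(xk)](k^{-1}z)|$ for $z \in B$.

Each subfamily $\ab$ provided by Proposition \ref{prop:arithmetic} satisfies, by Proposition \ref{prop:analytic},
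\[\int_{Q_0} |f[\ab]|^{\frac{14}{3}} \lesssim Y^{\frac43}\kappa^{-\frac43} + T^{-1} \ll Y^{\frac89}.\]
For the sixth moment, we multiply the first term by $\sup|f[\ab]|^{4/3} \lesssim \kappa^{4/3}T^{1/2}$. For the second term, we use instead $\sup|f[\ab]| \lesssim T^{1/2}$, which follows from \eqref{eqn:decay} and $\mm(\ab) \lesssim 1$. Altogether,
\[\int_B |g(xz)|^{\frac{14}{3}} \, dz \lesssim Y^{\frac89}, \qquad \int_B |g(xz)|^6 \, dz \lesssim Y^{\frac43} T^{\frac12}.\]
The first bound also holds for $Y > T^2$, since $g$ is then exponentially small by its Fourier expansion. We integrate it over $x \in \Gamma \backslash G$, where $\hgt^{8/9}$ is integrable, and obtain $\|g\|_{14/3} \lesssim 1$. Integrating the second bound over a compact set gives $\|g|_{\mathcal{K}}\|_6 \lesssim T^{1/12}$.
\end{proof}

\section{Bounds for Hecke Returns}
\label{sect:returns}

In this section and the next, we fix $\eta \in (0,\frac{1}{100})$ and $x \in G$ with $Y = \hgt(x) \leq T^2$. We take $\kappa$ with $T^\eta Y^{1/3} \leq \kappa \leq T$ and powers of two $\delta \leq w \leq \theta \leq 1$, and we put
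\begin{gather*}
n \coloneqq \frac{\theta}{w}, \qquad Z \coloneqq \kappa^2 n^{\frac12}, \qquad X \coloneqq \frac{Z}{\theta}, \qquad P \coloneqq X^{\frac12}, \\
\varphi_0 \coloneqq \max\Big\{\theta,\frac1n\Big\}, \qquad H_0 \coloneqq \frac{1}{Z\varphi_0}, \qquad Y_0 \coloneqq \frac{P}{H_0}.
\end{gather*}
The primes in our amplifier will have size $P$. The parameters on the second line are designed for the split case. As $\varphi_0 \geq (\theta/n)^{1/2}$, we have that
\begin{equation}
\label{eqn:parameters}
Z^2 \geq \max\{n,Y\}, \qquad T^\eta \leq P \leq T^2, \qquad Y_0 \geq \kappa^3 n^{\frac14} \geq T^{3\eta} Y.
\end{equation}
The letter $s$ denotes a power of two in $[1/n,1]$, so that $sZ^2 \geq 1$.

\subsection{Overlaps of Bushes}

For $h = (h_{ij}) \in M_2(\R)$, write
\[h^+ \coloneqq (h_{11}+h_{22}) + i(h_{12}-h_{21}), \qquad h^- \coloneqq (h_{11}-h_{22}) + i(h_{12}+h_{21}),\]
so that $4\det h = |h^+|^2 - |h^-|^2$. Define
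\begin{align*}
\EE & \coloneqq \{\mathrm{k}(\vartheta)\mathrm{a}(y)\mathrm{n}(\xi) : |\sin\vartheta| \leq C\theta, \ C^{-1} \leq y \leq C, \ |\xi| \leq Cw\}, \\
\CC_s & \coloneqq \{h \in M_2(\R) : |h^+| \leq C', \ |\Im h^+| \leq C'\theta, \ |h^-| \leq C's, \ |\Im h^-| \leq C's\theta\},
\end{align*}
with $C'$ large in terms of $C$. The set $\CC_s$ is convex and symmetric. Elements of both sets are bounded and have off-diagonal entries $O(\theta)$.

If a segment with endpoints $h,h'$ lies in $G \cap \CC_s$, then $\det(h-h') = 0$, so that $|(h-h')^+| = |(h-h')^-| \ll s$. Moreover, $h^{-1}h' - 1$ is nilpotent with off-diagonal entries $O(\theta)$. Consequently
\begin{equation}
\label{eqn:segment}
\text{every segment contained in $G \cap \CC_s$ has length $O(\min\{s,\theta\})$.}
\end{equation}

For the bush $\BB$ attached to $(z,I)$, choose $h_\BB \in G$ with $h_\BB i = z$ and $h_\BB 0 \in I$.

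\begin{lemma}
\label{lem:overlap}
The lifts of the cells of $\BB$ lie in $h_\BB\EE$. For every $h \in G$,
\[|\EE \cap h^{-1}\EE| \ll w^2 \sum_s \frac{1}{s} \mathbf{1}_{\CC_s}(h).\]
\end{lemma}

\begin{proof}
For $\xi \in I$ and $1 \leq y \leq 2$, the element $\mathrm{n}(\xi)\bar{\mathrm{n}}(-\psi'(z,\xi)/2)\mathrm{a}(y)$ takes the imaginary axis to the geodesic from $\xi$ through $z$. It thus equals $h_\BB\mathrm{k}(\vartheta)\mathrm{a}(y')$ with $\sin\vartheta \ll \theta$ and $y' \asymp 1$. Every element of one of the lifts is within $O(w)$ of such an element, which proves the first claim.

Suppose that $b = \mathrm{k}(\vartheta)\mathrm{a}(y)\mathrm{n}(\xi)$ and $hb$ both lie in $\EE$. Then $h$ is bounded with off-diagonal entries $O(\theta)$, so that $|h^+| \asymp 1$ and $e^{-2i\vartheta}h^+ = \pm|h^+|(1+O(\theta))$. The columns of $h\mathrm{k}(\vartheta)$ have inner product $O(w)$, and a calculation identifies this inner product as $\frac12\Im(e^{-2i\vartheta}h^+h^-)$. It follows that $\Im h^- \ll w + \theta|h^-|$, and so $h \in \CC_s$ for some $s \asymp \max\{1/n,|h^-|\}$. It also follows that $\vartheta$ lies in a set of measure $O(\min\{\theta,w/|h^-|\}) = O(w/s)$. The variable $\xi$ contributes a further factor $O(w)$.
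\end{proof}

Put $\Qf(v) \coloneqq v_1v_2$ for $v \in \R^2$. In the split case, we call $x_1 \in G$ \emph{cuspidal} if
\begin{equation}
\label{eqn:cuspidal}
|\Qf(v)| + \theta|v|^2 < \frac{1}{X} \quad \text{for some nonzero $v \in x_1^{-1}\Z^2$.}
\end{equation}
In the compact case, no point is cuspidal. A bush $\BB$ is called cuspidal if $xh_\BB$ is. For the rest of this section, $x_1$ and $x_2$ are noncuspidal points with $x^{-1}x_1$ and $x^{-1}x_2$ bounded.

\subsection{Bounds via the Geometry of Numbers}

Our first count, in the spirit of \cite{HT13}, places no condition on the determinant.

\begin{lemma}
\label{lem:integral}
For $1 \leq N \leq 4X$, there are $O(N^2sZ^2)$ elements $\gamma \in \OO$ with $x_1^{-1}\gamma x_1 \in N\CC_s$.
\end{lemma}

\begin{proof}
There are $O(N)$ choices for $\tr\gamma$. Let $\mathfrak{l}$ be the lattice of traceless elements of $x_1^{-1}\OO x_1$. By considering $2\gamma - \tr\gamma$, it suffices to show that $\mathfrak{l}$ has $O(NsZ^2)$ points in $2N\CC_s$. Let $\mathfrak{v}$ be their real span, which we may assume to be nonzero. By Blichfeldt's inequality, their number is at most a constant times the volume of $\mathfrak{v} \cap 2N\CC_s$ divided by the covolume of $\mathfrak{l} \cap \mathfrak{v}$. In dimensions $1$, $2$, and $3$, this volume is $O(N)$, $O(N^2s\theta)$, and $O(N^3s^2\theta^2)$ respectively. Each of these is $O(NsZ^2)$, as $N\theta \ll Z$.

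We may therefore assume that the covolume is less than a small constant, so that $\dim\mathfrak{v} \leq 2$. Let $e \in \mathfrak{l}$ be a generator of $\mathfrak{l} \cap \mathfrak{v}$ if $\dim\mathfrak{v} = 1$, and the commutator of a basis if $\dim\mathfrak{v} = 2$. The length of $e$ is comparable to the covolume, so the integer $\det e$ vanishes. We are thus in the split case, and $e$ is an integer multiple of the map $v' \mapsto (v \wedge v')v$ for some primitive $v \in x_1^{-1}\Z^2$. The covolume is $\gg |v|^2 \gg 1/Y$.

If $\dim\mathfrak{v} = 1$, then $|e^+| = |e^-|$, so the volume is $O(Ns)$. The count is $O(NsY)$, which suffices by \eqref{eqn:parameters}. If $\dim\mathfrak{v} = 2$, then $\mathfrak{v}$ consists of the traceless $h$ with $\tr(eh) = 0$. Explicitly, this condition reads
\[|v|^2 \Im h^+ = (v_1^2 - v_2^2)\Im h^- - 2\Qf(v)\Re h^-.\]
So $\mathfrak{v}$ is a Lipschitz graph over the $h^-$-plane, and $(|\Qf(v)| + \theta|v|^2)\Re h^- \ll N\theta|v|^2$ on $\mathfrak{v} \cap 2N\CC_s$. As $x_1$ is noncuspidal, $\Re h^- \ll NZ|v|^2$. The volume is $O(N^2s\theta Z|v|^2)$, and the count is again $O(NsZ^2)$.
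\end{proof}

\subsection{Bounds via the Separation of Rational Points}

The \emph{denominator} $d(\gamma)$ of $\gamma \in \OO \otimes \Q$ is the least positive integer $d$ with $d\gamma \in \OO$.

\begin{lemma}
\label{lem:rational}
Suppose that $Y \leq P$ and $1 \leq N \leq 4X$. Consider the $\gamma \in \OO \otimes \Q$ of determinant $1$ such that $x_1^{-1}\gamma x_2 \in \CC_s$ and $d(\gamma) \leq N$ is a product of primes in $[P,2P]$. In the split case, require also that
\begin{equation}
\label{eqn:good}
|x^{-1}v|^2 \geq H_0 \quad \text{for all nonzero $v \in \Z^2 \cap \gamma^{-1}\Z^2$.}
\end{equation}
The number of such $\gamma$ is $\lesssim NsZ^2$.
\end{lemma}

\begin{proof}
We count the points $h = x_1^{-1}\gamma x_2$. Cut $M_2(\R)$ into cubes of side $1/(2N)$. An element of $G$ is a Lipschitz function of $h^-$ and $\arg h^+$ on bounded sets, so the number of cubes meeting $G \cap \CC_s$ is
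\[\ll (1+Ns)(1+N\theta)(1+Ns\theta) \ll N + N^2s\theta + N^3s^2\theta^2 \ll NsZ^2.\]
If two of our points $h,h'$ lie in the same cube, then
\[\det(h-h') = \det(\gamma-\gamma') = 2 - \tr(\gamma^{-1}\gamma') \in \frac{1}{d(\gamma)d(\gamma')}\Z\]
has modulus less than $N^{-2}$, and so vanishes. In the compact case this forces $\gamma = \gamma'$, and we are done. The split case requires four more steps. Write $\Lambda_i \coloneqq x_i^{-1}\Z^2$.

\emph{Step 1: the points in a cube are collinear.} Suppose that a cube contains at least two points, one of which is $h_0$. The matrices $h_0^{-1}h - 1$ are nilpotent and their differences are singular, so they are proportional. Their common kernel meets $\Lambda_2$ nontrivially. All of the points in the cube therefore lie on a line $\{h \in G : hv = v'\}$. We may take $v = mv_0$ and $v' = m'v_0'$, with $v_0 \in \Lambda_2$ and $v_0' \in \Lambda_1$ primitive and $m,m'$ coprime positive integers.

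In oriented bases of the two lattices beginning with $v_0$ and $v_0'$, the points of this line have matrices $\left(\begin{smallmatrix} m'/m & t \\ 0 & m/m' \end{smallmatrix}\right)$. Hence $mm' \mid d(\gamma)$ for each of our points on it, and distinct values of $t$ differ by at least $mm'/N^2$. So our points on the line are $\gg |v||v'|/N^2$ apart. Since $|v| \asymp |v'|$, we deduce that $H_0 \ll |v|^2 \ll X$, the lower bound coming from \eqref{eqn:good}. Each of $m,m'$ is either $1$ or a prime in $[P,2P]$, since otherwise $|v|^2 \gg X^2/Y \geq XP$.

Let $l(v,v')$ be the length of the part of the line inside $\CC_s$. A cube contains at most one point more than $O(N^2/|v|^2)$ times its share of this length. It thus suffices to prove that
\begin{equation}
\label{eqn:linesum}
\sum_{(v,v')} \frac{l(v,v')}{|v|^2} \lesssim s\theta Z,
\end{equation}
the sum being over the pairs that arise in this way.

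\emph{Step 2: reduction to values of $\Qf$.} We split the sum dyadically, so that
\[|v|^2 \asymp H, \qquad \max\Big\{s,\theta,\frac{|v_1^2-v_2^2|}{|v|^2}\Big\} \asymp \varphi,\]
where $H_0 \ll H \ll X$ and $\varphi_0 \leq \varphi \leq 1$. Any $h \in G \cap \CC_s$ is $\pm 1 + O(s+\theta)$. Thus $v' = \pm v + O((s+\theta)|v|)$, and both vectors lie within an angle $O(\varphi)$ of the diagonals. Along the line, $\Im h^-$ varies at the rate $|v_1v_1' - v_2v_2'|/(|v||v'|)$, which is $\gg \varphi$ if $\varphi \geq C(s+\theta)$. This and \eqref{eqn:segment} give $l(v,v') \ll s\theta/\varphi$ in all cases. Furthermore,
\[\Qf(hv) - \Qf(v) = h_{11}h_{21}(v_1^2-v_2^2) + (h_{11}\Im h^- - h_{12}\Re h^-)v_2^2 + 2h_{12}h_{21}v_1v_2 \ll \nu \coloneqq \theta\varphi H.\]
So \eqref{eqn:linesum} follows once we show that the number of pairs with $\Qf(v) - \Qf(v') \ll \nu$ is
\begin{equation}
\label{eqn:pairs}
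\lesssim \varphi HZ = X\nu.
\end{equation}
Note that $\varphi HZ \gg 1$ because $H \gg H_0$.

A unimodular lattice has $O(1+\vartheta D^2)$ primitive vectors of length at most $D$ in any sector of angle $\vartheta$, since distinct directions make an angle $\gg D^{-2}$. The possible $v$, and likewise the possible $v'$, therefore fall into $O(1)$ sets of two kinds:
\begin{enumerate}[label=(\alph*)]
\item primitive vectors with $|v|^2 \asymp H$ in a sector of angle $\varphi/10$ within $O(\varphi)$ of a diagonal;
\item multiples $pv_0$ with $P \leq p \leq 2P$ of a single vector $v_0$ with $|v_0|^2 \asymp H/X \ll 1$, again within an angle $O(\varphi)$ of a diagonal.
\end{enumerate}
Sort the values of $\Qf$ into intervals of length $\nu$ and apply the Cauchy--Schwarz inequality. This reduces \eqref{eqn:pairs} to the case in which $v$ and $v'$ run over the \emph{same} set.

\emph{Step 3: sets of kind (a).} There are $O(1+\varphi H)$ pairs with $v = v'$. For the others, put $d \coloneqq v - v'$ and $e \coloneqq v + v'$. These are linearly independent, $e$ lies in the sector, and $|e| \asymp H^{1/2}$. Also $|d| \ll \varphi H^{1/2}$, since $2|\Qf(v)| = |v|^2(1+O(\varphi^2))$. We have that $d_1e_2 + d_2e_1 = 2(\Qf(v) - \Qf(v'))$. The line spanned by $d$ is thus within an angle $O(\vartheta)$ of the line spanned by $(-e_1,e_2)$, where $\vartheta \coloneqq \nu/(|d||e|)$.

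Write $d$ and $e$ as positive multiples of primitive vectors $d_0$ and $e_0$. We fix the dyadic sizes of $|d|$, of $|d_0| \asymp D$, and of $|e_0| \asymp D'$. Then $D,D' \ll H^{1/2}$ and $DD' \gg 1$. Choosing the shorter primitive vector first, we find that the number of pairs $(d_0,e_0)$ is
\[\ll \begin{dcases*}
(1+\varphi D'^2)(1+\vartheta D^2) & if $D' \leq D$, \\
(1+(\varphi+\vartheta)D^2)(1+\min\{\varphi,\vartheta\}D'^2) & if $D < D'$.
\end{dcases*}\]
In either case, this is $O(1 + \varphi DD' + \vartheta H + \varphi\vartheta(DD')^2)$. Each pair accounts for $O(|d||e|/(DD'))$ pairs $(d,e)$, and $|d||e| \ll \varphi H$. The total is $O(\varphi H + \nu H)$, which is acceptable as $H \ll X$.

\emph{Step 4: sets of kind (b).} The number of pairs of primes with $(p^2-p'^2)\Qf(v_0) \ll \nu$ is $O(P + \min\{X,\nu/|\Qf(v_0)|\})$. Since $H \asymp X|v_0|^2 \gg X/Y$, we have that $\varphi HZ \gg PY_0/Y \geq P$, so the first term is acceptable. The second is acceptable if $|\Qf(v_0)| \geq 1/(2X)$. Otherwise, the failure of \eqref{eqn:cuspidal} gives $\theta H \gg 1$. Moreover, $|\Qf(v_0)|/|v_0|^2 \ll Y/X \leq 1/P$, which forces $\varphi \gg 1$. Hence $\nu \gg 1$, and the bound $X$ is acceptable.
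\end{proof}

\section{Bounds for the Mass of Heavy Bushes}

\subsection{Bounds via Amplification}

For each $w$-cell, choose a smooth function $0 \leq F_\square \leq 1$ supported in $\widetilde{\square}$, with $\int_G F_\square \asymp w^2$ and with derivatives of order at most two bounded by $O(w^{-2})$.

\begin{lemma}
\label{lem:amplification}
Let $\NN_1,\ldots,\NN_R$ be disjoint nonempty sets of cells, each contained in a noncuspidal $(w,\theta)$-bush. Put $F_i \coloneqq \sum_{\square \in \NN_i} F_\square$, $F \coloneqq \sum_i F_i$, and $\widetilde{F}(y) \coloneqq \sum_{\gamma \in \Gamma} F(x^{-1}\gamma y)$. Then
\[\Big(\int_G \Phi_w(xh)F(h) \, dh\Big)^2 \lesssim \frac{\|\widetilde{F}\|_2^2}{\min\{P,Y_0\}} + \frac{R^2w^2Z^2}{X}.\]
\end{lemma}

\begin{proof}
The integral equals $\langle \Phi_w,\widetilde{F}\rangle$. If $Y > P$, the claim follows from \eqref{eqn:Phicusp}, since $\widetilde{F}$ is supported at height $\gg Y$. So assume that $Y \leq P$. Let $x_i \coloneqq xh_{\BB_i}$, where $\BB_i$ is the bush containing $\NN_i$. By Lemma \ref{lem:overlap}, for any $\gamma \in G$,
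\begin{equation}
\label{eqn:overlapF}
\int_G F_i(x^{-1}\gamma xh) F_j(h) \, dh \ll w^2 \sum_s \frac1s \mathbf{1}_{\CC_s}(x_i^{-1}\gamma x_j).
\end{equation}
Let $\Am$ be as in Lemma \ref{lem:Ramanujan}.

\emph{Case 1: $|\lambda_g(p)| \geq 1/2$ for at least half of the primes in $[P,2P]$.} For these primes $\Phi_w \leq 2\He_p\Phi_w$, so $\Phi_w \lesssim \Am\Phi_w \lesssim \Am^2\Phi_w$. As $\|\Phi_w\|_2 \lesssim 1$, we get
\[\langle \Phi_w,\widetilde{F}\rangle \lesssim \sum_i \langle \Am^4\widetilde{F_i},\widetilde{F_i}\rangle^{\frac12}.\]
By the Hecke relations, $\Am^4$ is bounded coefficientwise by a constant times
\[\sum_{N \in \{1,P,X\}} \frac{1}{XN} \sum_{\substack{N^2 \leq l \leq 16N^2 \\ (l,q) = 1}} \He_l.\]
Thus \eqref{eqn:overlapF} and Lemma \ref{lem:integral} give
\[\langle \Am^4\widetilde{F_i},\widetilde{F_i}\rangle \ll \sum_N \frac{w^2}{XN^2} \sum_s \frac{N^2sZ^2}{s} \lesssim \frac{w^2Z^2}{X},\]
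as required.

\emph{Case 2: $|\lambda_g(p)| < 1/2$ for at least half of the primes in $[P,2P]$.} Take such a prime. The cosets $\Gamma\gamma$ with $\gamma \in \bigcup_k p^{-k/2}\OO(p^k)$ form a $(p+1)$-regular tree with root $\Gamma$. In the split case, a neighbour $\Gamma\beta$ of the root corresponds to the sublattice $\Lambda_\beta \coloneqq p^{1/2}\beta^{-1}\Z^2$ of index $p$ in $\Z^2$. We call $\beta$ \emph{bad} if $|x^{-1}v|^2 < H_0$ for some nonzero $v \in \Lambda_\beta$, in which case $\hgt(\beta x) \geq Y_0$. Such a vector $v$ is not in $p\Z^2$, since $H_0 \leq P/Y$, and so its direction determines $\Lambda_\beta$. The number of bad neighbours is therefore $O(1+H_0)$, which is less than $p/2$ by \eqref{eqn:parameters}. All other neighbours, and all neighbours in the compact case, are called \emph{good}.

Apply the Hecke relation at the root and then at each of the $p_\ast \geq p/2$ good neighbours. This yields
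\[(p\lambda_g(p)^2 - p_\ast)\fb_w(y) = \sum_{\gamma \in \mathcal{A}_p} \fb_w(\gamma y) + p^{\frac12}\lambda_g(p) \sum_{\beta \text{ bad}} \fb_w(\beta y),\]
where $\mathcal{A}_p$ represents the vertices at distance two whose parent is good. The coefficient on the left has modulus at least $p/4$. Taking norms and averaging over our primes, we obtain, for bounded $h$,
\begin{equation}
\label{eqn:spread}
\Phi_w(xh) \lesssim \frac{1}{X} \sum_{\gamma \in \mathcal{A}} \Phi_w(\gamma xh) + \Am(\Phi_w \mathbf{1}_{\hgt \geq Y_0/C})(xh), \qquad \mathcal{A} \coloneqq \bigcup_p \mathcal{A}_p.
\end{equation}
We integrate against $F$ and square. By \eqref{eqn:Phicusp} and Lemma \ref{lem:Ramanujan}, the second term contributes
\[\lesssim \frac{\|\Am\widetilde{F}\|_2^2}{Y_0} \lesssim \frac{\|\widetilde{F}\|_2^2}{Y_0} + P(Rw\theta)^2,\]
which is acceptable since $P\theta^2 \leq Z^2/X$. By the Cauchy--Schwarz inequality on $\Gamma \backslash G$ and unfolding, the first term contributes
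\begin{equation}
\label{eqn:unfolded}
\lesssim \frac{1}{X^2} \sum_{\gamma_1 \in \Gamma\mathcal{A}} \sum_{\gamma_2 \in \mathcal{A}} \int_G F(x^{-1}\gamma_1^{-1}\gamma_2xh) F(h) \, dh.
\end{equation}

Let $\gamma \coloneqq \gamma_1^{-1}\gamma_2$, where $\gamma_1,\gamma_2$ have denominators $p_1,p_2$. In the product of the trees, the vertex $\Gamma\gamma$ is reached from $\Gamma\gamma_2$ by moving a distance two in the $p_1$-tree. A given $\gamma$ thus occurs $O(P^3)$ times if $\gamma \in \Gamma$, $O(P)$ times if $d(\gamma) = p_1 = p_2$, and $O(1)$ times in the remaining case $d(\gamma) = p_1p_2$. In the last two cases, the good parent $\beta$ of $\gamma_2$ lies on the path in the $p_2$-tree from the root to $\Gamma\gamma$. In the split case this gives $\Z^2 \cap \gamma^{-1}\Z^2 \subseteq \Lambda_\beta$, so that \eqref{eqn:good} holds. We now use \eqref{eqn:overlapF} and Lemma \ref{lem:rational}, with $N = 2P$ and with $N = 4X$. They show that \eqref{eqn:unfolded} is
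\[\lesssim \frac{P^3}{X^2}\|\widetilde{F}\|_2^2 + \frac{R^2w^2}{X^2} \sum_s \frac{P \cdot PsZ^2 + XsZ^2}{s} \lesssim \frac{\|\widetilde{F}\|_2^2}{P} + \frac{R^2w^2Z^2}{X}. \qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:arithmetic}}

\begin{proof}
We first claim that one can remove from $\ab(x)$ a set of $w$-cells of total mass $\lesssim Y\kappa^{-4}$, after which the amplitudes in each $(w,\theta)$-bush sum to at most $T^{2\eta}\kappa n^{3/4}$.

If $X \leq \kappa^4$, then $1/w = nX/Z \leq \kappa^2n^{1/2}$. By the Cauchy--Schwarz inequality and $\mm(\ab(x)) \lesssim 1$, each of these sums is $\lesssim (n/w)^{1/2} \leq \kappa n^{3/4}$, and nothing need be removed. Assume henceforth that $X > \kappa^4$.

We remove all cells of all cuspidal bushes $\BB$. For $x_1 = xh_\BB$, a primitive vector $v$ as in \eqref{eqn:cuspidal} has $|v|^2 < 1/Z$. It is therefore a shortest vector, and $|v|^2 \asymp 1/Y$. For $b \in \EE$, the vector $b^{-1}v$ has squared length $\asymp 1/Y$ and satisfies $\Qf(b^{-1}v) \ll 1/X$. Hence $\hgt(xh_\BB b\,\mathrm{a}(X/Y)^{\pm 1}) \gg X$ for one of the signs. By \eqref{eqn:masscells}, \eqref{eqn:stabiliser}, and \eqref{eqn:Phicusp}, the mass removed is $\lesssim Y/X \leq Y\kappa^{-4}$.

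Call a subset of a noncuspidal bush \emph{heavy} if its amplitudes sum to at least $T^\eta\kappa n^{3/4}$. Suppose that the sets $\NN_i$ in Lemma \ref{lem:amplification} are heavy. By \eqref{eqn:majorant}, the left-hand side there is
\[\gg w^3\Big(\sum_i \sum_{\square \in \NN_i} A(\square)\Big)^2 \geq T^{2\eta}R^2w^3\kappa^2n^{\frac32} = T^{2\eta}\frac{R^2w^2Z^2}{X}.\]
The last term in that lemma is thus absorbed, and
\begin{equation}
\label{eqn:absorbed}
T^{2\eta}\frac{R^2w^2Z^2}{X} \leq w^3\Big(\sum_i \sum_{\square \in \NN_i} A(\square)\Big)^2 \lesssim \frac{\|\widetilde{F}\|_2^2}{\min\{P,Y_0\}}.
\end{equation}

We check that the existence of a heavy set implies that $\kappa^4 \lesssim \min\{P,Y_0\}$. If $Y_0 \leq P$, then $\kappa^2n^{-1/2} \leq Z\varphi_0 \leq 1$, and so $Y_0 \geq \kappa^3n^{1/4} \geq \kappa^4$. If $P < Y_0$, take $R = 1$. By \eqref{eqn:overlapF}, \eqref{eqn:stabiliser}, \eqref{eqn:segment}, and $Y \leq Y_0$,
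\[\|\widetilde{F}\|_2^2 \ll w^2 \sum_s \frac{1 + Y\min\{s,\theta\}}{s} \lesssim w^2\Big(n + \frac{Y_0\theta}{\varphi_0}\Big) = w^2\Big(n + \frac{Z^2}{P}\Big).\]
Then \eqref{eqn:absorbed} gives $T^{2\eta}Z^2/P \lesssim n + Z^2/P$, whence $\kappa^4 = Z^2/n \lesssim P$.

For each power of two $A \in [1/n,T]$, choose a maximal collection of disjoint heavy sets consisting of cells with $A \leq A(\square) < 2A$, and remove these cells. If there are $N > 0$ of them, then $\|\widetilde{F}\|_2^2 \ll YNw^2$. By \eqref{eqn:absorbed}, their mass is $\asymp wA^2N \lesssim Y\kappa^{-4}$. By maximality, the remaining amplitudes in any bush sum to $O(1 + T^\eta\kappa n^{3/4}\log T)$. This proves the claim.

Applying the claim to all pairs $(w,\theta)$, we obtain a set $\mathbb{B}_\kappa \subseteq \T$ of mass $\lesssim Y\kappa^{-4}$, off which $\ab(x)$ is $T^{2\eta}\kappa$-regular. It is empty once $\kappa \geq T^{1/4}$, since then $X \leq \kappa^4$ for every $(w,\theta)$. Let $\kappa$ run through the numbers $2^kT^\eta Y^{1/3}$ with $k \geq 0$, and group the indices $\tau$ according to the least $\kappa$ with $\tau \notin \mathbb{B}_\kappa$. The first group has mass $\lesssim 1$, and every later group lies in $\mathbb{B}_{\kappa/2}$. Since $\eta$ is arbitrary, the proposition follows on renaming $T^{2\eta}\kappa$ as $\kappa$.
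\end{proof}

\section{Bounds for Sums of Wave Packets via the Square Function}

No arithmetic is used from now on. Fix a large integer $J$, and put $K \coloneqq \lfloor T^{1/J}\rfloor$ and $L \coloneqq K^{1/J}$. Implied constants may depend on $J$. We write $A \lessapprox B$ if $A \ll K^{O(1)}B$ with an \emph{absolute} exponent $O(1)$. Thus a factor of $L$ may be lost at each of $J$ steps.

Divide $Q_0$ into $K^2$ equal squares, its \emph{children}, and repeat. For $0 \leq j \leq J-1$, a square $Q$ of \emph{level $j$} has the parameters
\[\rho_j \coloneqq K^{-j}, \qquad \alpha_j \coloneqq \alpha_Q = \delta K^{\frac{j}{2}}, \qquad \delta_j \coloneqq \delta_Q = \delta K^{-\frac{j}{2}}.\]
Note that $\delta_j = \rho_j\alpha_j$ and $\alpha_j\delta_j = 1/T$. For coefficients $\ab = (a_\tau)_{\tau \in \T_Q}$, we write $f[\ab] \coloneqq \sum a_\tau f_\tau$ and
\[\mm(\ab) \coloneqq \delta_j \sum_{\tau} |a_\tau|^2, \qquad S[\ab](z) \coloneqq \sum_{|\Delta_\tau(z)| \leq 2L\delta_j} |a_\tau|^2.\]
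A \emph{family on $Q$} will always have $\mm(\ab) \ll 1$, and its nonzero coefficients will have modulus at least $T^{-100}$. They thus fall into $O(\log T)$ dyadic ranges. For an interval $I$, let
\[\T_Q(z,I,w) \coloneqq \{\tau \in \T_Q : \xi_\tau \in I, \ |\Delta_\tau(z)| \leq w\}.\]

\subsection{Change of Scale}

\begin{lemma}
\label{lem:descent}
Let $\ab$ be a family on a square $Q$ of level $j \leq J-2$, and let $Q'$ be a child of $Q$. There is a family $\ab'$ on $Q'$, the \emph{descendant} of $\ab$, such that $f[\ab'] = f[\ab] + O(T^{-90})$ on $Q'$ and
\begin{align}
\label{eqn:l2descent}
\delta_{j+1} \sum_{\tau' \in \T_{Q'}(z,I,w)} |a'_{\tau'}|^2 & \leq 2\delta_j \sum_{\tau \in \T_Q(z,I^+,w^+)} |a_\tau|^2, \\
\label{eqn:l1descent}
\sum_{\tau' \in \T_{Q'}(z,I,w)} |a'_{\tau'}| & \ll \frac{w}{\delta_{j+1}} \sum_{\tau \in \T_Q(z,I^+,w^+)} |a_\tau|
\end{align}
for all $z \in Q'^\ast$, all $w \geq \delta_{j+1}$, and all $I$. Here $w^+ \coloneqq w + L\delta_j/2$ and $I^+$ is the closed $2\alpha_{j+1}$-neighbourhood of $I$. Moreover, $\mm(\ab') \leq 2\mm(\ab)$, and the sum of $\rho_{j+1}\mm(\ab')$ over all children is $O(L\rho_j\mm(\ab))$.
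\end{lemma}

\begin{proof}
Expand $\alpha_j^{-1/2}\sum a_\tau e_\tau$ in the frame attached to $Q'$. Up to a negligible error, this expresses $f[\ab]$ on $Q'$ as the sum over $\tau' \in \T_{Q'}$ of $f_{\tau'}$ with the coefficient
\begin{equation}
\label{eqn:kernel}
\sum_{\tau \in \T_Q} \Big(\frac{\alpha_{j+1}}{\alpha_j}\Big)^{\frac12} \langle e_\tau,e_{\tau'}\rangle a_\tau.
\end{equation}
The matrix $(\langle e_\tau,e_{\tau'}\rangle)$ has operator norm at most $1$. The kernel in \eqref{eqn:kernel} is $O(1)$ and vanishes unless $|\xi_\tau - \xi_{\tau'}| \leq 2\alpha_{j+1}$. In that case, the phase $T\Theta$ of $e_\tau\overline{e_{\tau'}}$ satisfies $\Theta^{(k)} \ll \rho_j$ for $k \geq 2$ and
\[\Theta'(\xi_\tau) = \Delta_\tau(z) - \Delta_{\tau'}(z) + O(\delta_j) \quad \text{for every $z \in Q'^\ast$.}\]
By integration by parts, the entries with $|\Theta'(\xi_\tau)| > L\delta_j/4$ are negligible. We define $\ab'$ by deleting these entries from \eqref{eqn:kernel} and then discarding coefficients smaller than $T^{-100}$.

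A coefficient indexed by $\T_{Q'}(z,I,w)$ now involves only indices in $\T_Q(z,I^+,w^+)$. The operator norm bound gives \eqref{eqn:l2descent} and $\mm(\ab') \leq 2\mm(\ab)$. Each $\tau$ contributes to $O(w/\delta_{j+1})$ of these coefficients, which gives \eqref{eqn:l1descent}. Finally, $\delta_j \leq \rho_{j+1}$, so $\tau$ contributes only to the $O(KL)$ children within $O(L\rho_{j+1})$ of $\ell_\tau$. This gives the last claim.
\end{proof}

\subsection{Bilinear and High--Low Estimates}

The following bilinear estimate is classical \cite{Hor73}.

\begin{lemma}
\label{lem:bilinear}
If $b_1,b_2$ are supported in intervals at distance at least $\vartheta$ from each other, then
\[\int_{3Q_0} |Eb_1|^2|Eb_2|^2 \ll \frac{\|b_1\|_2^2\|b_2\|_2^2}{T^2\vartheta}.\]
\end{lemma}

\begin{proof}
In the double integral for $Eb_1 \cdot Eb_2$, substitute $\sigma = (\xi_1+\xi_2,\xi_1\xi_2)$, which has Jacobian $|\xi_1-\xi_2|$. The result is $\int b(\sigma)e^{-(1/2+iT)\Psi(z,\sigma)} \, d\sigma$, where $\Psi = \log|\zeta^2 - \sigma_1\zeta + \sigma_2|^2$ and $\|b\|_2^2 \ll \|b_1\|_2^2\|b_2\|_2^2/\vartheta$. At $\sigma = 0$, we have that $\nabla_\sigma\Psi = 2\Re(-\zeta^{-1},\zeta^{-2})$, which is a local diffeomorphism at $\zeta = i$. The mixed Hessian of $\Psi$ is thus invertible for $c_0$ small. By H\"{o}rmander's $L^2$ theorem for nondegenerate phases \cite{Hor73}, the operator has norm $O(1/T)$.
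\end{proof}

Next is a form of the high--low lemma of Guth, Solomon, and Wang \cite{GSW19}.

\begin{lemma}
\label{lem:highlow}
Let $Q$ have level $j \geq 1$, and let $\LL \subseteq \T_Q$ and $\Omega \subseteq 3Q$. Suppose that for every $z \in \Omega$,
\[\#\{\tau \in \LL : |\Delta_\tau(z)| \leq 2L\delta_j\} \geq r, \qquad \#\{\tau \in \LL : |\Delta_\tau(z)| \leq 3\delta_{j-1}\} \ll K^{\frac12}L^{-2}r.\]
Then $r^2|\Omega| \lessapprox \rho_j\delta_j\#\LL$.
\end{lemma}

\begin{proof}
Let $h_\tau$ be the indicator function of the $2L\delta_j$-neighbourhood of $\ell_\tau$ minus $2LK^{-1/2}$ times that of its $\delta_{j-1}$-neighbourhood. It has mean zero in the direction normal to $\ell_\tau$, and $\sum_{\tau \in \LL} h_\tau \geq r/2$ on $\Omega$. Let $\beta \geq \mathbf{1}_{3Q}$ be a bump function adapted to $Q^\ast$. It suffices to show that $\sum_{\tau'} |\int \beta h_\tau h_{\tau'}| \lessapprox \rho_j\delta_j$ for each $\tau$.

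Each integral is $\lessapprox \rho_j\delta_j$. If the two lines make an angle $\asymp \vartheta \geq \alpha_j$, use the signed distances to them as coordinates. The area element is then $\asymp 1/\vartheta$, and the mixed second derivative of $\beta$ is $O((\vartheta\rho_j)^{-2})$. The two vanishing means give
\[\Big|\int \beta h_\tau h_{\tau'}\Big| \ll \frac{\delta_{j-1}^4}{\vartheta^3\rho_j^2} \lessapprox \rho_j\delta_j\Big(\frac{\alpha_j}{\vartheta}\Big)^3.\]
By \eqref{eqn:lines}, the number of $\tau'$ at an angle at most $\vartheta$ whose strip meets that of $\tau$ in $Q^\ast$ is $\lessapprox (\vartheta/\alpha_j)^2$. Summing over dyadic $\vartheta \geq \alpha_j$ completes the proof.
\end{proof}

\subsection{A Square Function Inequality}

The proof of the next result uses the broad--narrow decomposition \cite{BG11,Gut18} and adapts the argument of Guth, Maldague, and Wang \cite{GMW24}.

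\begin{proposition}
\label{prop:square}
For any family $\ab$ on a square $Q_\circ$ of level $j_0$, we have that
\[\int_{Q_\circ} |f[\ab]|^{\frac{14}{3}} \lessapprox \Big(\int_{3Q_\circ} S[\ab]^3\Big)^{\frac23} (\rho_{j_0}\mm(\ab))^{\frac13} + T^{-20}.\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to broad points.} Call an interval \emph{long} if its length is at least $100K\alpha_{j_0}$, and \emph{short} otherwise. Starting with $[-\frac12,\frac12)$, repeatedly divide each long interval into $K$ equal parts. For each resulting interval $I$, let $\ab_I$ be the subfamily with $\xi_\tau \in I$, and put
\[\Sigma_I \coloneqq \int_{3Q_\circ} S[\ab_I]^3, \qquad M_I \coloneqq \rho_{j_0}\mm(\ab_I).\]
Note that $\int_{Q_\circ} S[\ab_I] \lessapprox M_I$.

Let $N_0 \coloneqq \lceil \log T\rceil^{2J+1}$. For long $I$, let $\Br_I(z)$ be the $N_0$-th largest of the numbers $|f[\ab_{I'}](z)|$, where $I'$ runs over the $K$ parts of $I$. Then $|f[\ab_I]| \leq N_0\max_{I'}|f[\ab_{I'}]| + K\Br_I$. Iterating at most $J$ times, we find that
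\[|f[\ab]| \lessapprox \max_{I \text{ short}} |f[\ab_I]| + \max_{I \text{ long}} \Br_I.\]
By H\"{o}lder's inequality, the sum of $\Sigma_I^{2/3}M_I^{1/3}$ over intervals of a given length is at most the main term in the proposition.

For short $I$, the sum $S[\ab_I](z)$ has $\lessapprox 1$ terms, so $|f[\ab_I]|^2 \lessapprox S[\ab_I]$ up to a negligible error. H\"{o}lder's inequality gives $\int_{Q_\circ} S[\ab_I]^{7/3} \lessapprox \Sigma_I^{2/3}M_I^{1/3}$. It remains to show, for a long interval $I$ of length $\theta$ and for $V \geq T^{-10}$, that
\begin{equation}
\label{eqn:levelset}
V^{\frac{14}{3}} |\{z \in Q_\circ : \Br_I(z) \geq V\}| \lessapprox \Sigma_I^{\frac23}M_I^{\frac13}.
\end{equation}

\emph{Step 2: pigeonholing.} Let $j_1$ be the largest level with $100K\alpha_{j_1} \leq \theta$, so that $\theta \lessapprox \alpha_{j_1}$. Take a part $I'$ of $I$ and powers of two $A_{j_0},\ldots,A_{j_1}$. We define \emph{retained families} on the squares $Q \subseteq Q_\circ$ of levels $j_0,\ldots,j_1$ as follows. On $Q_\circ$, retain the coefficients of $\ab_{I'}$ with modulus in $[A_{j_0},2A_{j_0})$. On a square of level $j > j_0$, form the descendant of the retained family of its parent, and retain the coefficients with modulus in $[A_j,2A_j)$. All of the functions $e_\tau$ that occur are supported within $4\alpha_{j_1}$ of $I'$.

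Suppose that $|f[\ab_{I'}](z)| \geq V$. We can choose the $A_j$ successively so that, on each square containing $z$, the retained sum has modulus $\gg V(\log T)^{-J}$ at $z$. Let $r_j$ be the power of two such that the number of retained indices of level $j$ with $|\Delta_\tau(z)| \leq L\delta_j$ lies in $[r_j,2r_j)$. There are $O((\log T)^{2J})$ possible sequences $(A_j,r_j)_j$. So if $\Br_I(z) \geq V$, then three parts of $I$ give the same sequence, and two of them, say $I_1$ and $I_2$, are not adjacent.

At an acceptable cost, we may fix $I_1$, $I_2$, and the sequence. Let $U$ be the corresponding set of points $z$, and put $F_j \coloneqq A_j^2r_j$. By \eqref{eqn:decay},
\begin{equation}
\label{eqn:triangle}
V \lessapprox A_jr_j = \frac{F_j}{A_j} \quad \text{for $j_0 \leq j \leq j_1$.}
\end{equation}

\emph{Step 3: a fourth power bound.} Fix $\xi_0 \in I \cap [-2c_0,2c_0]$. At level $j$, cut the plane into \emph{tiles}, namely rectangles of dimensions $\frac{c_0}{10}\delta_j \times \frac{c_0}{10}\delta_j/\theta$ in the coordinates $(\psi'(z,\xi_0),z_2)$. For every retained $\tau$, the function $\Delta_\tau$ varies by $O(\delta_j)$ on a tile. For $Q$ of level $j$, let $\Omega_Q \subseteq 3Q$ be the union of the tiles meeting $U \cap Q$.

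On such a tile, the two retained sums agree up to a negligible error with $Eb_1$ and $Eb_2$, where $\|b_i\|_2^2 \ll F_j/\alpha_j$ and the supports are $\theta/(2K)$-separated. By Lemma \ref{lem:bilinear}, the integral of $|Eb_1Eb_2|^2$ over the tile is $\lessapprox F_j^2\delta_j^2/\theta$, which is comparable to $F_j^2$ times its area. Hence
\begin{equation}
\label{eqn:fourth}
V^4|U| \lessapprox F_j^2 \sum_{Q \text{ of level } j} |\Omega_Q|.
\end{equation}
At each point of $\Omega_Q$, at least $r_j$ indices retained from $I_1$ have $|\Delta_\tau| \leq 2L\delta_j$. In particular, $S[\ab_I] \geq F_{j_0}$ on $\Omega_{Q_\circ}$, and so
\begin{equation}
\label{eqn:V4}
V^4|U| \lessapprox \frac{\Sigma_I}{F_{j_0}}.
\end{equation}

\emph{Step 4: a sixth power bound.} We claim that
\begin{equation}
\label{eqn:V6}
V^6|U| \lessapprox F_{j_0}^2M_I.
\end{equation}
Suppose first that $F_j \leq L^2F_{j-1}$ for all $j_0 < j \leq j_1$. Since $r_{j_1} \ll L\theta/\alpha_{j_1} \lessapprox 1$, \eqref{eqn:triangle} gives $V^2 \lessapprox F_{j_1} \lessapprox F_{j_0}$. Also $F_{j_0}|U| \leq \int_{Q_\circ} S[\ab_I] \lessapprox M_I$, and \eqref{eqn:V6} follows.

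Otherwise, let $j$ be the first level with $F_j > L^2F_{j-1}$, so that $F_{j-1} \lessapprox F_{j_0}$. Let $Q$ have level $j$, and let $\LL_Q$ be its set of indices retained from $I_1$. For $z \in U \cap Q$, \eqref{eqn:l2descent} shows that
\[A_j^2 \, \#\{\tau \in \LL_Q : |\Delta_\tau(z)| \leq L\delta_{j-1}/2\} \ll K^{\frac12}F_{j-1} < K^{\frac12}L^{-2}A_j^2r_j.\]
The first inequality implies that $F_j \lessapprox F_{j_0}$. The two together verify the remaining hypothesis of Lemma \ref{lem:highlow} on $\Omega_Q$. By \eqref{eqn:fourth}, Lemma \ref{lem:highlow}, and the last claim of Lemma \ref{lem:descent},
\[V^4|U| \lessapprox A_j^4\rho_j\delta_j \sum_Q \#\LL_Q \lessapprox A_j^2M_I.\]
Since $A_j \lessapprox F_{j_0}/V$ by \eqref{eqn:triangle}, we again obtain \eqref{eqn:V6}.

Raising \eqref{eqn:V4} and \eqref{eqn:V6} to the powers $2/3$ and $1/3$ and multiplying gives \eqref{eqn:levelset}.
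\end{proof}

\section{Bounds for Regular Sums of Wave Packets}

We say that a family $\ab$ on a square $Q$ of level $j$ has \emph{density at most $\mathfrak{d}$} if
\begin{equation}
\label{eqn:density}
\delta_j \sum_{\tau \in \T_Q(z,I,w)} |a_\tau|^2 \leq \mathfrak{d}w \quad \text{whenever $z \in Q^\ast$, $\delta_j \leq w \leq \rho_j$, and $|I| \leq w/\rho_j$.}
\end{equation}
This implies that $|a_\tau|^2 \leq \mathfrak{d}$ for every $\tau$.

\subsection{Bounds for Densities via Regularity}

Let $\ab$ be a $1$-regular family on $Q_0$. The case $\theta = w$ of \eqref{eqn:regular} shows that all amplitudes are at most $1$. Suppose that $z \in Q_0^\ast$, $R \geq 1$, $\delta \leq w \leq \theta \leq 1$, and $|I| \ll \theta$. By moving $z$ horizontally, we can cover $\T_{Q_0}(z,I,Rw)$ by $O(R)$ bushes with parameters comparable to $(w,\theta)$. Hence
\begin{equation}
\label{eqn:top}
\delta \sum_{\tau \in \T_{Q_0}(z,I,Rw)} |a_\tau|^2 \ll Rw\Big(\frac{\theta}{w}\Big)^{\frac34}, \qquad \sum_{\tau \in \T_{Q_0}(z,I,R\delta)} |a_\tau| \ll R\Big(\frac{\theta}{\delta}\Big)^{\frac34}.
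\end{equation}

\begin{lemma}
\label{lem:density}
Let $Q_0 \supset Q_1 \supset \cdots \supset Q_j$ be squares of consecutive levels. Let $\ab^{(0)}$ be $1$-regular, and let $\ab^{(i+1)}$ be the descendant on $Q_{i+1}$ of an arbitrary subfamily of $\ab^{(i)}$. Then $\ab^{(j)}$ has density $\lessapprox \rho_j^{-3/4}$.
\end{lemma}

\begin{proof}
Take $z$, $w$, and $I$ as in \eqref{eqn:density}, and put $\theta \coloneqq w/\rho_j \geq \alpha_j$. Let $i$ be the least level with $\delta_i \leq w$. By repeated use of \eqref{eqn:l2descent}, the left-hand side of \eqref{eqn:density} is
\begin{equation}
\label{eqn:leveli}
\ll \delta_i \sum_{\tau \in \T_{Q_i}(z,I',Lw)} |a^{(i)}_\tau|^2
\end{equation}
for some interval $I'$ of length $O(\theta)$. If $i = 0$, the first bound in \eqref{eqn:top} completes the proof.

If $i \geq 1$, then $w < \delta_{i-1}$. We apply \eqref{eqn:l1descent} $i$ times. The first application loses $O(LK^{1/2})$ and each later one loses $O(L)$. By the second bound in \eqref{eqn:top},
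\[\sum_{\tau \in \T_{Q_i}(z,I'',Lw)} |a^{(i)}_\tau| \lessapprox \Big(\frac{|I''| + \alpha_i}{\delta}\Big)^{\frac34}\]
for any interval $I''$. Taking $I''$ to be a point bounds the largest coefficient in \eqref{eqn:leveli}, and taking $I'' = I'$ bounds the sum of the moduli. As $\alpha_i\delta_i = \delta^2$, we conclude that \eqref{eqn:leveli} is
\[\lessapprox \delta_i\Big(\frac{\alpha_i\theta}{\delta^2}\Big)^{\frac34} = \delta_i^{\frac14}\theta^{\frac34} \leq w\rho_j^{-\frac34}. \qedhere\]
\end{proof}

\subsection{Bounds via the Two-Ends Furstenberg Inequality}

We identify a nearly vertical line with the point of $\R^2$ given by its slope and intercept. The following theorem rests on the Furstenberg set estimate of Orponen--Shmerkin \cite{OS23} and Ren--Wang \cite{RW23}.

\begin{theorem}[Wang--Wu {\cite[Theorem 2.1]{WW24}, \cite[Theorem 1.5 with $t = 1$]{WW25}}]
\label{thm:WW}
Fix $0 < \e_2 < \e_1 < 1$, $\e > 0$, and $C \geq 1$. Let $\LL$ be a set of $\sigma$-separated lines, at most $Cr/\sigma$ of which lie in any ball of radius $r \geq \sigma$. For each $\ell \in \LL$, let $W(\ell)$ be a union of $\sigma$-discs in the part of the $\sigma$-neighbourhood of $\ell$ inside the unit disc. Suppose that $|W(\ell)| \geq \lambda\sigma$, and that each $\sigma \times \sigma^{\e_1}$ piece of this neighbourhood contains at most a proportion $C\sigma^{\e_2}$ of $W(\ell)$. Then
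\[\Big|\bigcup_{\ell \in \LL} W(\ell)\Big| \gg \sigma^{\e+\frac{\e_1}{2}} \lambda^{\frac12} \sum_{\ell \in \LL} |W(\ell)|.\]
\end{theorem}

We convert this into a third moment bound for the square function.

\begin{lemma}
\label{lem:twoends}
Let $\ab$ be a family of density at most $\mathfrak{d}$ on a square $Q$ of level $j \leq J-5$. One can associate at most $L$ children of $Q$ to each $\tau \in \T_Q$ so that the following holds. For each child $Q'$, the subfamily $\mathbf{b}$ of indices not associated to $Q'$ satisfies
\[\int_{3Q'} S[\mathbf{b}]^3 \lessapprox \mathfrak{d}^2\rho_j\mm(\ab).\]
\end{lemma}

\begin{proof}
By the triangle inequality, we may assume that all nonzero coefficients have modulus $\asymp A$, and we consider only their indices. Cover $3Q$ by a grid of \emph{pixels}, namely squares of side $L\delta_j$. Group the pixels into square \emph{blocks} of side $\asymp \rho_{j+1}$. We mark blocks for each $\tau$ in stages, starting with none.

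At stage $k$, we say that $\tau$ \emph{visits} a pixel if $|\Delta_\tau| \leq 2L\delta_j$ somewhere on it and its block is not marked for $\tau$. Let $\mu_k$ be the number of indices visiting a given pixel, and let $I_k$ be the sum of $\mu_k^3$ over all pixels. For a power of two $r$, let $W_r(\tau)$ be the set of pixels visited by $\tau$ with $r \leq \mu_k < 2r$. To pass to stage $k+1$, we mark for $\tau$ every block that contains more than $L^{-1/2}\#W_r(\tau)$ pixels of $W_r(\tau)$ for some $r$. The $I_k$ are nonnegative integers of size $T^{O(1)}$, so $I_{k+1} \geq I_k/2$ for some $k \ll \log T$. We fix this $k$.

Associate $Q'$ to $\tau$ if $3Q'$ meets a block that is marked for $\tau$ at stage $k$. There are $O(L^{1/2}(\log T)^2)$ such children, which is at most $L$. The integral in the lemma is $\lessapprox A^6\delta_j^2I_k$, so we may assume that $I_k > 0$.

Let $W_r'(\tau)$ be the part of $W_r(\tau)$ that $\tau$ still visits at stage $k+1$. Then
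\[\sum_{r,\tau} r^2\#W_r'(\tau) \geq \frac14 \sum \mu_k^2\mu_{k+1} \geq \frac{I_k}{8}, \qquad \sum_{r,\tau} r^2\#W_r(\tau) \leq I_k.\]
The pairs with $\#W_r'(\tau) \geq \#W_r(\tau)/16$ thus contribute at least $I_k/16$ to the first sum. By pigeonholing, there are $r$, $\nu$, and a set $\LL$ of indices such that
\begin{equation}
\label{eqn:Ik}
I_k \lessapprox r^2\nu\#\LL, \qquad \#W_r'(\tau) \asymp \#W_r(\tau) \asymp \nu \quad \text{for $\tau \in \LL$.}
\end{equation}
For these $\tau$, each block contains a proportion $O(L^{-1/2})$ of $W_r'(\tau)$.

Rescale by $1/\rho_j$ about $z_Q$, and let $\sigma$ be a power of two of size $CL\alpha_j$. By \eqref{eqn:density} and \eqref{eqn:lines}, a dyadic square of side $t \geq \sigma$ in the space of lines contains $O(Nt/\sigma)$ elements of $\LL$, where $N \coloneqq \mathfrak{d}L/A^2$. Choose a maximal $\LL' \subseteq \LL$ having at most $t/\sigma$ elements in each such square. The maximal squares in which equality holds are disjoint and cover $\LL$, so $\#\LL' \gg \#\LL/N$. At the cost of a constant factor, we may assume that $\LL'$ is $\sigma$-separated.

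Replace each pixel of $W_r'(\tau)$ by a $\sigma$-disc that contains it and is centred on $\ell_\tau$. We apply Theorem \ref{thm:WW} with $\lambda \asymp \nu\sigma$, $\e = 1/J$, $\e_1 = 3/(J-j)$, and $\e_2 = J^{-3}$. Its hypotheses hold and its loss is acceptable, because $K^{-2} \leq \sigma^{\e_1} \leq K^{-1}$ and $L^{-1/2} \leq \sigma^{\e_2}$. We obtain
\[(\nu\sigma)^{\frac12}\frac{\nu\#\LL}{N} \lessapprox \#\bigcup_{\tau \in \LL'} W_r'(\tau) \leq \frac{I_k}{r^3} \lessapprox \frac{\nu\#\LL}{r}.\]
Hence $r^2\nu \lessapprox N^2/\sigma$. Inserting this into \eqref{eqn:Ik} gives
\[A^6\delta_j^2I_k \lessapprox \mathfrak{d}^2\frac{\delta_j^2}{\alpha_j}A^2\#\LL \ll \mathfrak{d}^2\rho_j\mm(\ab). \qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:analytic}}

\begin{proof}
Divide by $\kappa$, so that $\ab$ is $1$-regular and $\mm(\ab) \ll 1$, and discard the coefficients smaller than $T^{-100}$. The sup-norm bound follows from \eqref{eqn:decay} and the second bound in \eqref{eqn:top} with $\theta = 1$ and $R = L$.

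We define families $\ab_Q$ on the squares of level at most $J-4$, starting with $\ab_{Q_0} \coloneqq \ab$. Given $\ab_Q$ at a level $j \leq J-5$, apply Lemma \ref{lem:twoends} to it. For each child $Q'$, let $\ab_{Q'}$ be the descendant of the subfamily associated to $Q'$, and let $\mathbf{b}_{Q'}$ be the descendant of the complementary subfamily. By Lemma \ref{lem:descent},
\begin{equation}
\label{eqn:recursion}
f[\ab_Q] = f[\ab_{Q'}] + f[\mathbf{b}_{Q'}] + O(T^{-90}) \quad \text{on $Q'$.}
\end{equation}
Each index is associated to at most $L$ children, so
\begin{equation}
\label{eqn:flux}
\sum_{Q \text{ of level } j} \mm(\ab_Q) \leq (2L)^j\mm(\ab) \lessapprox \mm(\ab).
\end{equation}

By Lemma \ref{lem:density}, $\ab_Q$ has density $\mathfrak{d} \lessapprox \rho_j^{-3/4}$. By \eqref{eqn:l2descent}, passing to a descendant increases the square function on $3Q'$ by a factor of at most $2K^{1/2}$. Proposition \ref{prop:square} and Lemma \ref{lem:twoends} therefore give, for each of the $K^2$ children,
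\[\int_{Q'} |f[\mathbf{b}_{Q'}]|^{\frac{14}{3}} \lessapprox (\mathfrak{d}^2\rho_j\mm(\ab_Q))^{\frac23}(\rho_j\mm(\ab_Q))^{\frac13} + T^{-20} \lessapprox \mm(\ab_Q) + T^{-20}.\]
At the last level $j = J-4$, we have that $\#\T_Q \lessapprox 1$ and $\rho_j \lessapprox \delta_j$. Since $|a_\tau|^2 \leq \mathfrak{d}$, the trivial bound gives
\[\int_Q |f[\ab_Q]|^{\frac{14}{3}} \lessapprox \mathfrak{d}^{\frac43}\rho_j\mm(\ab_Q) \lessapprox \mm(\ab_Q).\]
We iterate \eqref{eqn:recursion} and sum over the $O(T^2)$ squares using \eqref{eqn:flux}. The result is
\[\int_{Q_0} |f[\ab]|^{\frac{14}{3}} \ll T^{O(1/J)}(\mm(\ab) + T^{-18}).\]
Taking $J$ large in terms of $\e$ and restoring the factor $\kappa \leq T$ completes the proof.
\end{proof}

\section{Obstacles to Further Improvements}
\label{sect:limits}

Conjecture \ref{conj:IS} for a given $p$ implies the sup-norm exponent $1/p$ on compact sets. The natural limit of an argument that does not improve on \cite{IS95} is thus $p = 24/5$. Corollary \ref{cor:Lp} attains the corresponding limit for every $p \geq 6$, but Theorem \ref{thm:main} falls short of it. We indicate two reasons; nothing above depends on these remarks.

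\subsection{The Regularity Condition}

The exponent $14/3$ in Proposition \ref{prop:analytic} cannot be increased. Take $a_\tau = T^{-1/8}$ when $\ell_\tau$ passes through the centre of $Q_0$, and $a_\tau = 0$ otherwise. This family is $O(1)$-regular and has mass $\asymp T^{-1/4}$, while $|f[\ab]| \gg T^{3/8}$ on a disc of radius $\asymp 1/T$. Since $T^{3p/8-2} \leq T^{-1/4}$ only for $p \leq 14/3$, one would have to lower the exponent $3/4$ in \eqref{eqn:regular}.

\subsection{The Third Moment of the Square Function}

The exponent $14/3$ also arises from the third moment in Proposition \ref{prop:square}. That moment reflects Szemer\'{e}di--Trotter configurations of $1/w$ tubes of width $w$. Our amplification argument shows that substantially fewer than $1/w$ such tubes carry little mass. It does not show the same for $1/w$ tubes, since separation counts rational points of denominator at most $X$ efficiently only at scales above $1/X$.

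\end{document}
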